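\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LS}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\XX}{\mathcal X}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\title{ON THE SARD PROPERTY AND ISOSPECTRAL DEFORMATIONS FOR CONVEX BILLIARDS OF SOBOLEV CLASS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a boundary arc of a strictly convex planar billiard table \emph{inaudible} if no modification of this arc that leaves the table strictly convex and $C^1$ changes the length spectrum. We prove that for every $p<\infty$ there is a table of Sobolev class $W^2_p$ with an inaudible arc. Hence dynamical spectral rigidity fails for strictly convex domains of class $C^{1,\alpha}$, for every $\alpha<1$. The cause is a failure of the Sard property: for some $N\le Cp$ the lengths of the $N$-periodic orbits fill an interval.

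The results are sharp in the Sobolev scale. For every table of class $W^2_p$ the lengths of the orbits of period $N\le 2p-2$ form a null set. A table belonging to all the classes $W^2_p$, $p<\infty$, has length spectrum of measure zero and no inaudible arc.

\medskip
\noindent{\bf Key words:} {\it convex billiards, length spectrum, spectral rigidity, Morse--Sard theorem, Sobolev classes, Hausdorff measure}
\end{abstract}

\section{Introduction}

By a \emph{table} we mean a bounded convex domain $\Omega\subset\R^2$ whose boundary is of class $C^1$ and contains no segment. An \emph{$N$-periodic orbit} is an inscribed polygon $(X_i)_{i\in\Z/N\Z}$, $X_i\ne X_{i+1}$, which obeys the reflection law at each vertex ($N$ need not be the least period). Let $\LS_N(\Omega)$ be the set of lengths of these orbits. The \emph{length spectrum} is
$$
\LS(\Omega)=\bigcup_{N\ge2}\LS_N(\Omega)\ \cup\ \{k|\partial\Omega|:\ k=1,2,\dots\},
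$$
where $|\partial\Omega|$ is the perimeter.

This set is the dynamical counterpart of the Laplace spectrum. For a smooth table of positive curvature it contains the positive singularities of the wave trace (see \cite{AM}, \cite{GM}). Accordingly, Sarnak's conjecture \cite{Sar} that isospectral plane domains are isolated has a dynamical version, formulated by J.~De Simoi, V.~Kaloshin and Q.~Wei \cite{DKW}. A domain $\Omega_0$ is \emph{dynamically spectrally rigid} in a class of domains if every $C^1$ family $\Omega_t$ in this class with $\LS(\Omega_t)=\LS(\Omega_0)$ consists of isometric domains. The problem is whether every convex table is rigid.

Rigidity was proved in \cite{DKW} in the class of axially symmetric $C^9$ tables close to a circle, and in \cite{FKS} for dihedrally symmetric tables close to an ellipse. Tables of low global smoothness have also been studied. Rigidity holds for certain piecewise analytic stadia \cite{CKZ}, and an infinitesimal version for long circular stadia was obtained recently in \cite{Shi}. In the opposite direction, there are isospectral pairs of non-convex domains with corners \cite{GWW}, and non-isometric smooth tables with the same Marvizi--Melrose invariants \cite{BK}. We know of no earlier example, in any class of regularity, of a nontrivial deformation of a convex planar table which preserves the whole length spectrum.

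The proof of rigidity in \cite{DKW} starts from the following \emph{Sard property}.

\begin{thm}[see Lemma~4.1 in \cite{DKW}]\label{T0}
If a table $\Omega$ is of class $C^3$, then $\LS(\Omega)$ has Lebesgue measure zero.
\end{thm}

It forces the perimeter, and the length of every orbit that varies continuously with $t$, to stay constant along an isospectral family. The billiard and its length spectrum, however, are defined for every $C^1$ table. How much smoothness does the Sard property require, and does rigidity survive without it?

We treat these questions in the Sobolev scale. A table is of class $W^2_p$ if the arclength parametrization of its boundary is, that is, if the curvature is a function in $L_p$. Such a table is of class $C^{1,1-1/p}$. We call a nonempty open arc $\Gamma\subset\partial\Omega$ \emph{inaudible} if
$$
\LS(\Omega')=\LS(\Omega)\quad\mbox{for every table $\Omega'$ with }\ \partial\Omega'\supset\partial\Omega\setminus\Gamma .
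$$

\begin{thm}\label{T1}
There is an absolute constant $C_0$ with the following property. For every $p\in[1,\infty)$ there exist a table $\Omega$ of class $W^2_p$ and a compact set $K\subset\partial\Omega$ of upper box dimension less than $1/2$ such that $\partial\Omega\setminus K$ is of class $C^\infty$, its curvature is bounded away from zero, and
\begin{itemize}
\item[(i)] $\LS_N(\Omega)$ contains an interval for some $N\le C_0\,p$; in particular, $\LS(\Omega)$ contains a half-line;
\item[(ii)] $\Omega$ has an inaudible arc $\Gamma\subset\partial\Omega\setminus K$. Modifications of $\Gamma$ also preserve the multiplicity of every length, i.e., the cardinality of the set of orbits of this length.
\end{itemize}
\end{thm}

Moving $\Gamma$ in the normal direction by $t\varphi$, where $\varphi\in C^\infty_0(\Gamma)$ is arbitrary and $|t|$ is small, we get an isospectral family. If $\varphi\ge0$ and $\varphi\not\equiv0$, the area increases strictly with $t$. This gives

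\begin{cor}\label{C1}
For every $p<\infty$ and every $\alpha<1$ there is a table which is not dynamically spectrally rigid among strictly convex domains of class $W^2_p\cap C^{1,\alpha}$. It admits an infinite-dimensional family of isospectral deformations.
\end{cor}

\begin{rem}
These deformations preserve the unmarked spectrum, as the definition of rigidity requires. They need not preserve the marked length spectrum or the Laplace spectrum. We do not settle the rigidity problem for $C^2$ or smoother tables. The next theorem shows that our mechanism is not available there.
\end{rem}

\subsection{The sharpness of Theorem~\ref{T1}}

\begin{thm}\label{T2}
Let $\Omega$ be a table.
\begin{itemize}
\item[(i)] If $\Omega$ is of class $W^2_{2m}$ for an integer $m\ge1$, then $\LS_N(\Omega)$ has measure zero for all $N\le 4m+2$.
\item[(ii)] If $\Omega$ is of class $W^2_p$ for all $p<\infty$ (for instance, of class $C^{1,1}$), then $\LS(\Omega)$ has measure zero and $\Omega$ has no inaudible arc.
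\end{itemize}
\end{thm}

\begin{rem}
Thus the class $W^2_p$ contains a table with an inaudible arc if and only if $p<\infty$. Further, let $N(p)$ be the least $N$ such that $\LS_N(\Omega)$ has positive measure for some table of class $W^2_p$. Then
$$
2p-2<N(p)\le C_0\,p\qquad(2\le p<\infty).
$$
\end{rem}

\subsection{Application to the action spectrum of convex bodies}

Let $\mathbb D$ be the closed unit disc. Every periodic orbit in $\Omega$ lifts to a generalized closed characteristic on the boundary of the Lagrangian product $\overline\Omega\times\mathbb D\subset\R^4$, with action equal to its length (see \cite{AO}). So Theorem~\ref{T1}(i) yields

\begin{cor}
There is a convex body in $\R^4$ for which every sufficiently large number is the action of a generalized closed characteristic.
\end{cor}

For smooth bodies the set of actions is nowhere dense (cf.\ \cite{HZ}).

\medskip
We close with the origin of the ideas used below. Critical values can fill an interval by H.~Whitney's example \cite{Wh}, and N.~Kuiper \cite{Kui} found this phenomenon for the double normals of convex bodies in $\R^n$, $n\ge4$. For planar billiards the phase space has dimension two for every period, and convexity imposes a monotonicity constraint at each vertex. The main new step is Lemma~\ref{L-scales}, which reconciles this constraint with a large Cantor set of orbits. The interval is then filled by Kakeya's argument on subsums of a series \cite{Kak}. To control grazing trajectories we extend a theorem of B.~Halpern \cite{Hal} by means of V.~Lazutkin's coordinate \cite{Laz}. In Theorem~\ref{T2} we discard the nondifferentiability points with a Luzin property for Hausdorff measure, as is done in the Morse--Sard theorems for Sobolev mappings in \cite{BKK} and \cite{FKR}.

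\section{Preliminaries}

We write $\HH^s$ for the Hausdorff measure. The segments of a trajectory are called \emph{links}. For a polygon $X=(X_i)$ put $\Pi(X)=\sum_i|X_{i+1}-X_i|$. The vector $-\nabla_{X_i}\Pi$ is the sum of the unit vectors pointing from $X_i$ to $X_{i\pm1}$. Hence an inscribed polygon is an orbit if and only if each $\nabla_{X_i}\Pi$ is a positive multiple of the outer normal at $X_i$.

\subsection{On the billiard map}\label{S-map}

The oriented lines meeting $\Omega$ form a smooth surface, and they cross $\partial\Omega$ transversally. Let $T\ell$ be the line obtained by reflecting $\ell$ at the point where it leaves $\Omega$. Then $T$ is a homeomorphism. It is a $C^\infty$ diffeomorphism near $\ell$ if $\partial\Omega$ is $C^\infty$ near this point. If $\bar\ell$ denotes the reversed line, then $T^{-1}\bar\ell=\overline{T\ell}$.

Let $\gamma$ be the arclength parametrization of $\partial\Omega$, and let the chord $[\gamma(x),\gamma(x')]$ make the angles $\phi,\phi'$ with the boundary. The standard measure on lines equals
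\begin{equation}\label{meas}
\sin\phi\,dx\,d\phi=\sin\phi'\,dx'd\phi'=\frac{\sin\phi\,\sin\phi'}{|\gamma(x)-\gamma(x')|}\,dx\,dx',
\end{equation}
and is therefore preserved by $T$. These classical formulas need only $\gamma\in C^1$.

Suppose that tables $\Omega_j$ converge to a table $\Omega$ in the Hausdorff distance. A limit of support lines is a support line, so the tangent lines converge uniformly. This has two consequences.
\begin{itemize}
\item[(B1)] If a link of a trajectory in $\Omega_j$ converges to a nondegenerate chord of $\Omega$, then each subsequent link converges to the corresponding link of the trajectory of this chord in $\Omega$.
\item[(B2)] Suppose that the lengths of all links of a trajectory in $\Omega_j$ tend to zero uniformly as $j\to\infty$. Then the links become uniformly tangent to the boundary, and the ratio of a link to the arc which it subtends tends to $1$ uniformly. Since reflection preserves the tangential velocity, for large $j$ the trajectory advances along the boundary in one direction.
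\end{itemize}

\subsection{On grazing trajectories}

Halpern \cite{Hal} showed that in a $C^2$ table a trajectory can make infinitely many reflections in finite time, while in a $C^3$ table of positive curvature it cannot. We need a version of the latter fact for curves that are rough but very well approximable by smooth ones.

\begin{lem}\label{L-graze}
Let $f$ be a $C^1$ function on an open interval $J$ such that $|f'|\le\frac12$ and $f'(t)-t/2$ is nondecreasing. Suppose that for arbitrarily large $W$ there is $w\in C^3(J)$ with
\begin{equation}\label{approx}
w'\ge\tfrac12,\qquad |w'|,\,|w''|,\,|w'''|\le W,\qquad |f'-w|\le W^{-42}.
\end{equation}
Then there is no strictly monotone convergent sequence $t_n\in J$ such that $(t_n,f(t_n))$ are consecutive reflection points of a trajectory above the graph of $f$.
\end{lem}

The proof is given in the Appendix.

\section{An interval in the length spectrum (Theorem~\ref{T1}(i))}\label{S-int}

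Throughout this section $\theta\in(0,\frac1{100})$ is a small absolute constant, and
$$
A=\lceil4\theta^{-6}\rceil+1 .
$$
The constants in the symbols $O(\cdot)$ are absolute. In particular, they do not depend on $\theta$ or $p$. The other parameters are chosen in the order $N,\xi,\tau,s_0$.

\subsection{Proof of Theorem~\ref{T1}(i): the system of scales}

Our orbits will be indexed by the subsets of a countable set of \emph{digits}. Adding a digit $d$ shifts the $i$-th vertex by $r_i(d)$ and turns the mirror required there by an angle of order
$$
R_i(d):=\max\{r_{i-1}(d),r_i(d),r_{i+1}(d)\}.
$$
In the next lemma, (a) will give convexity, (b) the Sobolev regularity, (c) the interval of lengths, and (d) the control of grazing trajectories.

\begin{lem}\label{L-scales}
There is an even $N$, $20\le N\le C_0p$, such that for every sufficiently large $s_0$ the following holds. There exist a set $D$, consisting of $A$ digits of each integer \emph{level} $s\ge s_0$, and positive integer powers $r_i(d)$ of $\theta$, where $i\in\Z/N\Z$ and $d\in D$, such that:
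\begin{itemize}
\item[(a)] for each $i$ the numbers $r_i(d)$ are pairwise distinct, and $r_i(d)>r_i(d')$ implies $R_i(d)>R_i(d')$;
\item[(b)] $R_i(d)\le r_i(d)^{1-\frac1{2p}}$;
\item[(c)] if $d$ has level $s$, then $r_i(d)=\theta^{3s}$ for two non-adjacent indices $i$, and $r_i(d)\le\theta^{3s+1}/N$ for all other indices;
\item[(d)] for each $i$ there are arbitrarily small $h>0$ such that every digit satisfies $r_i(d)\ge h$ or $R_i(d)\le h^{200}$.
\end{itemize}
\end{lem}

\begin{proof}
Put
$$
q=\lfloor4p\rfloor+1,\quad \lambda=\frac q{q-2},\quad \omega=Aq,\quad n=17\omega+1,\quad N=4n .
$$
Let $\nu(s)\in\{0,1,2\}$ be the residue of $\lfloor\log_2\log_2s\rfloor$ modulo $3$. The digits of level $s$ are the $A$ pairs $d=(s,j)$ with
$$
j\equiv s\pmod q,\qquad 8\nu(s)\omega<j\le(8\nu(s)+1)\omega .
$$
Note that $0<j<n$. Let $\psi_k$ be the increasing enumeration of the positive integers that are congruent to neither $k$ nor $k+1$ modulo $q$. Then $|\psi_k(m)-\lambda m|\le4$, and we may assume that $\psi_k(m)>m$ for $m\ge s_0$. For $d=(s,j)$ define $m_0,\dots,m_n$ by
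$$
m_j=s,\qquad m_{k+1}=\psi_k(m_k)\ \ (k\ge j),\qquad m_k=\psi_k(m_{k+1})\ \ (k<j),
$$
and put $e_k=3m_k+\sgn(k-j)$. Then
\begin{equation}\label{ek}
|e_k-3s\lambda^{|k-j|}|\le C(p).
\end{equation}
Finally, put
$$
r_{2k}=\theta^{e_k}\ \ (0\le k\le n),\qquad r_{2k+1}=\min\{r_{2k},r_{2k+2}\}\ \ (0\le k<n),\qquad r_{-i}=r_i .
$$
Thus $R_{2k}=r_{2k}$ and $R_{2k+1}=\max\{r_{2k},r_{2k+2}\}$. By symmetry it suffices to consider $0\le i\le2n$.

Since $1>1/\lambda>1-\frac1{2p}$, properties (b) and (c) follow from (\ref{ek}) when $s_0$ is large. The two indices in (c) are $\pm2j$.

Let us prove (a). The function $d\mapsto m_k$ is injective on the digits with $j\le k$. Indeed, by induction on $k$, the values $m_k=\psi_{k-1}(m_{k-1})$ for $j<k$ are distinct and not congruent to $k$, whereas $m_k=s\equiv k$ for $j=k$. In the same way, by downward induction, it is injective on the digits with $j\ge k$. As $e_k$ determines both $m_k$ and $\sgn(k-j)$, the function $d\mapsto e_k$ is injective. This proves (a) for $i=2k$.

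For $i=2k+1$ the exponents of $R_i$ and $r_i$ are, respectively,
$$
\begin{array}{llll}
3m+\sgn(k-j) &\mbox{and}& 3\psi_k(m)+1, & \mbox{where } m=m_k,\mbox{ if } j\le k;\\[3pt]
3m+\sgn(k+1-j) &\mbox{and}& 3\psi_k(m)-1, & \mbox{where } m=m_{k+1},\mbox{ if } j\ge k+1 .
\end{array}
$$
If two digits have different $m$, both exponents are strictly ordered in the same way as $m$. If they have the same $m$, they belong to different rows. The two signs cannot both vanish, because this would give $k\equiv m\equiv k+1$. So both exponents are strictly larger for the digit in the first row. This proves (a).

To prove (d), let $i\in\{2k,2k+1\}$. Put $t_\nu=|k-8\nu\omega|$ for $\nu=0,1,2$, and $t_3=t_0$. If $k\le8\omega$, then $t_2-t_1=8\omega$; otherwise $t_3-t_1=8\omega$. In both cases $t_{\nu+1}-t_\nu\ge4\omega$ for some $\nu$. Take $S=2^{2^l}$ with a large $l\equiv\nu+1\pmod 3$. Then $\nu(s)=\nu$ on $[\sqrt S,S)$ and $\nu(s)\equiv\nu+1$ on $[S,S^2)$. By (\ref{ek}), the exponents of $r_i$ and $R_i$ are at most
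$$
e:=4S\lambda^{t_\nu+\omega+1}
$$
for all digits of level $s<S$. For all digits of level $s\ge S$ they are at least
$$
2S\lambda^{t_{\nu+1}-\omega-1}\ge\tfrac12\lambda^{\omega}e\ge Ae\ge200\,e .
$$
(For $s<\sqrt S$ and for $s\ge S^2$ these bounds hold simply because $S$ is large.) So we can take $h=\theta^e$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}(i): the initial orbit}

The numbers $u_i=\cos(1+2\pi i/N)$, $i\in\Z/N\Z$, are pairwise distinct. They satisfy $u_{i-1}-2u_i+u_{i+1}=-2\kappa u_i$, where $\kappa=1-\cos(2\pi/N)>0$. For small $\xi>0$ consider the narrow zigzag
$$
P_i=\Bigl(\xi u_i,\ \tfrac12(-1)^{i+1}(1-\kappa\xi^2u_i^2)\Bigr).
$$
Its length lies in $(N-1,N+1)$. Let $\mathbf n_i$ be the unit bisector of the angle $P_{i-1}P_iP_{i+1}$, and let $(\mathbf t_i,\mathbf n_i)$ be a positive orthonormal frame.

For even $i$ the sum of the unit vectors from $P_i$ to $P_{i\pm1}$ is $(-2\kappa\xi u_i,2)+O(\xi^2)$. So the line $P_i+\R\mathbf t_i$ has slope $\kappa\xi u_i+O(\xi^2)$, and any other vertex $P_l$ with even $l$ lies above it, at the height $\frac12\kappa\xi^2(u_l-u_i)^2+O(\xi^3)$. The case of odd $i$ is symmetric. Hence, for small $\xi$,
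\begin{equation}\label{pos}
\langle Q-P_i,\mathbf n_i\rangle>0\qquad\mbox{for }\ Q\in\{P_l:l\ne i\}\cup\{(\pm1,0),(\pm N,0)\}.
\end{equation}

Write a nearby polygon as $X_i=P_i+x_i\mathbf t_i+y_i\mathbf n_i$, and put
$$
\mu_i=-\partial\Pi/\partial y_i,\qquad \Phi_i=\mu_i^{-1}\,\partial\Pi/\partial x_i .
$$
The reflection law holds at $X_i$ exactly when the mirror has slope $\Phi_i$ in the frame $(\mathbf t_i,\mathbf n_i)$. The function $\Phi_i$ depends only on $X_{i-1},X_i,X_{i+1}$ and vanishes for $x=y=0$. As $\xi\to0$, the function $\Pi$ converges smoothly near the origin to
$$
\sum_i\sqrt{(x_i+x_{i+1})^2+(1-y_i-y_{i+1})^2}.
$$
For this limit, at the origin, $\mu_i=2$ and $d\Phi_i=\sigma_i(dx)$, where
$$
\sigma_i(v):=\tfrac12v_{i-1}+v_i+\tfrac12v_{i+1}.
$$
So we can fix $\xi$, and then $\tau\in(0,1)$, such that on the cube $|x_l|,|y_l|\le\tau$
\begin{equation}\label{lin}
|\mu_i-2|\le\theta,\qquad \|d\Phi_i-\sigma_i(dx)\|\le\theta .
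\end{equation}
Here the norm is the sum of the absolute values of the coefficients.

\begin{lem}\label{L-base}
After decreasing $\tau$, there is a continuous family of $C^\infty$ tables of positive curvature whose perimeters cover $[8,4N]$ and whose boundaries all contain the pairwise disjoint arcs
\begin{equation}\label{par}
\{P_i+t\,\mathbf t_i+\tfrac14t^2\,\mathbf n_i:\ |t|\le\tau\}.
\end{equation}
\end{lem}

\begin{proof}
Let $R\in\{1,N\}$ and $\mathbf e(\vartheta)=(\cos\vartheta,\sin\vartheta)$. Consider the points $P_i$ with the directions $\mathbf t_i$, and the points $(\pm R,0)$ with the directions $(0,\pm1)$. Order them cyclically by direction. Let $P,P'$ be consecutive, with directions $\vartheta_1<\vartheta_2$. Then $\vartheta_2-\vartheta_1<\pi$, and by (\ref{pos}) the vector $P'-P$ lies in the open cone spanned by $\mathbf e(\vartheta_1)$ and $\mathbf e(\vartheta_2)$. Therefore
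$$
P'-P=\int_{\vartheta_1}^{\vartheta_2}\varrho_R(\vartheta)\,\mathbf e(\vartheta)\,d\vartheta
$$
for a smooth positive function $\varrho_R$, whose germs at the endpoints may be prescribed. At the direction $\mathbf t_i$ we prescribe the radius of curvature of the parabola (\ref{par}), and at the vertical directions a constant.

The resulting function $\varrho_R$ on the circle is the radius of curvature of a table whose boundary contains the arcs (\ref{par}) for small $\tau$. The same is true for all convex combinations of $\varrho_1$ and $\varrho_N$. For $R=1$ the table lies in $[-1,1]^2$, and for $R=N$ its diameter is at least $2N$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}(i): the singular arcs}

For $E\subset D$ put $x_i(E)=\sum_{d\in E}r_i(d)$ and $x(E)=(x_i(E))_i$. By Lemma~\ref{L-scales}(a), each $x_i$ is a homeomorphism of $\{0,1\}^D$ onto a Cantor set $K_i\subset[0,\delta]$. Here $\delta=\max_ix_i(D)$ tends to zero as $s_0\to\infty$. We take $\delta<\tau/2$.

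For a fixed $i$, enumerate the digits as $d_1,d_2,\dots$ in the order of decreasing $r_i$. By (a),
\begin{equation}\label{lac}
r_i(d_l)\le R_i(d_l)\le\theta^l,\qquad r_i(d_{l+1})\le\theta r_i(d_l),\qquad R_i(d_{l+1})\le\theta R_i(d_l).
\end{equation}
Fixing $E\cap\{d_1,\dots,d_l\}$ splits $K_i$ into $2^l$ \emph{clusters} of generation $l$, each of diameter at most $\theta^l$. So the upper box dimension of $K_i$ is less than $1/2$. Each cluster of generation $l-1$ consists of two clusters of generation $l$, separated by a \emph{gap of type $d_l$}.

Fix a nondecreasing $C^\infty$ function $\chi$ on $[0,1]$ which equals $0$ near $0$, equals $1$ near $1$, and has $\int_0^1\chi=\frac14$.

\begin{lem}\label{L-arcs}
If $s_0$ is large, there are continuous nondecreasing functions $g_i:\R\to[0,3\delta]$, vanishing on $(-\infty,0]$ and constant on $[\max K_i,\infty)$, such that for
$$
f_i(t)=\frac{t^2}4+\int_0^tg_i
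$$
the following assertions hold.
\begin{itemize}
\item[(i)] For every $E\subset D$ the polygon with the coordinates $x_i=x_i(E)$, $y_i=f_i(x_i)$ obeys the reflection law in the graphs of the $f_i$.
\item[(ii)] Let $E\ne E'$, let $d$ be the digit of $E\triangle E'$ with the largest $r_i$, and suppose that $d\in E$. Then
\begin{align}
x_i(E)-x_i(E')&=(1+O(\theta))\,r_i(d),\label{dx}\\
g_i(x_i(E))-g_i(x_i(E'))&=(\tfrac12+O(\theta))\,\bigl(r_{i-1}(d)+r_i(d)+r_{i+1}(d)\bigr).\label{dg}
\end{align}
\item[(iii)] On every gap $(a,b)$ of $K_i$,
\begin{equation}\label{gap}
g_i(t)=g_i(a)+\bigl(g_i(b)-g_i(a)\bigr)\,\chi\Bigl(\frac{t-a}{b-a}\Bigr).
\end{equation}
\item[(iv)] $f_i\in W^2_p(-\tau,\tau)$, and $f_i$ satisfies the hypotheses of Lemma~\ref{L-graze} on $(-\tau/2,\tau/2)$.
\end{itemize}
\end{lem}

\begin{proof}
Consider the space of $N$-tuples $f=(f_i)$ of $1$-Lipschitz functions on $[0,\delta]$ vanishing at $0$, with the uniform metric. For such $f$ put $\phi_i(x)=\Phi_i\bigl(x,(f_l(x_l))_l\bigr)$. By (\ref{lin}),
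\begin{equation}\label{phi}
|\phi_i(x)-\phi_i(x')-\sigma_i(x-x')|\le\theta\max_{l=i,\,i\pm1}|x_l-x_l'| .
\end{equation}
Define $g_i$ on $K_i$ by
$$
g_i(x_i(E))=\phi_i(x(E))-\tfrac12x_i(E).
$$
In the situation of (ii), formula (\ref{lac}) gives (\ref{dx}). It also gives
$$
x_l(E)-x_l(E')=r_l(d)+O(\theta R_i(d))\qquad\mbox{for }l=i,\ i\pm1 .
$$
Together with (\ref{phi}) this yields (\ref{dg}). Thus $g_i$ is continuous and increasing on $K_i$, with $g_i(0)=0$ and $g_i\le3\delta$. Extend it to the gaps by (\ref{gap}) and to the two half-lines by constants. Put $\tilde f_i(t)=t^2/4+\int_0^tg_i$.

For small $\delta$ the map $f\mapsto\tilde f$ sends our space to itself. By (\ref{lin}) and (\ref{gap}), changing $f$ by $\e$ changes $g_i$ by at most $\theta\e$, and $\tilde f$ by at most $\delta\theta\e$. So the map has a fixed point. For this fixed point $f_i'(x_i(E))=\phi_i(x(E))$, which is (i).

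It remains to prove (iv). By (\ref{dg}), the oscillation of $g_i$ on a cluster of generation $l$ is $O(R_i(d_{l+1}))=O(\theta^l)$. Hence $g_i(K_i)$ is a null set. Since $g_i$ is continuous, monotone, and smooth off $K_i$, it is absolutely continuous. There are $2^{l-1}$ gaps of type $d_l$. By (ii), (iii) and Lemma~\ref{L-scales}(b),
$$
\int|g_i'|^p\le C^p\sum_l2^l\,r_i(d_l)\Bigl(\frac{R_i(d_l)}{r_i(d_l)}\Bigr)^p\le C^p\sum_l2^l\theta^{l/2}<\infty .
$$

Now take $h$ as in Lemma~\ref{L-scales}(d), and let $d_1,\dots,d_l$ be the digits with $r_i\ge h$. Then $2^l\le\theta^{-l}\le1/h$. Let $g^h$ vanish at $0$ and have derivative $g_i'$ on the gaps of types $d_1,\dots,d_l$ and derivative $0$ elsewhere. This function is $C^\infty$, because $\chi$ is constant near the endpoints, and its first three derivatives are $O(h^{-3})$. Summing the oscillations of $g_i$ over the clusters of generation $l$, we get
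$$
|g_i-g^h|=O\bigl(2^lR_i(d_{l+1})\bigr)=O(h^{199}).
$$
So for small $h$ condition (\ref{approx}) holds with $w=t/2+g^h$ and $W=h^{-4}$. Finally, $|f_i'|\le\tau/4+3\delta\le\frac12$ on $(-\tau/2,\tau/2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}(i): the lengths}

Denote by $\Lambda(E)$ the length of the orbit from Lemma~\ref{L-arcs}(i). It is a continuous function on $\{0,1\}^D$.

\begin{lem}\label{L-inc}
If $d\notin E$ is a digit of level $s$, then
$$
\tfrac14\theta^{6s}\le\Lambda(E\cup\{d\})-\Lambda(E)\le\theta^{6s}.
$$
\end{lem}

\begin{proof}
Write $r_i=r_i(d)$, $R_i=R_i(d)$, $\rho=\theta^{3s}$, and $x^t=x(E)+tr$ for $0\le t\le1$. The derivative of $\Pi\bigl(x,(f_l(x_l))_l\bigr)$ with respect to $x_i$ is $\mu_i(\phi_i-f_i')$. So the increment equals $\sum_iS_i$, where
$$
S_i=r_i\int_0^1\mu_i\,\bigl(\phi_i(x^t)-f_i'(x^t_i)\bigr)\,dt .
$$
The integrand vanishes at $t=0$ and at $t=1$. By (\ref{phi}),
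\begin{equation}\label{phit}
\phi_i(x^t)-\phi_i(x^0)=t\sigma_i(r)+O(\theta R_i).
\end{equation}
Since $f_i'$ is monotone, it follows that $f_i'(x_i^t)-f_i'(x_i^0)=O(R_i)$, and so $S_i=O(r_iR_i)$. By Lemma~\ref{L-scales}(c), the indices with $r_i\ne\rho$ contribute $O(\theta\rho^2)$ in total.

Let $i$ be one of the two indices with $r_i=\rho$. Then $r_{i\pm1}\le\theta\rho$, and the mean value of (\ref{phit}) is $(\frac12+O(\theta))\rho$. The segment $[x_i^0,x_i^1]$ has length $\rho$ and contains a gap of type $d$, of length $(1+O(\theta))\rho$. By (\ref{dg}), the function $g_i$ increases by $(\frac12+O(\theta))\rho$ both over the segment and over the gap. Hence, by (\ref{gap}), the mean value of $f_i'(x^t_i)-f_i'(x_i^0)$ is
$$
\Bigl(\frac14+\frac12\int_0^1\chi+O(\theta)\Bigr)\rho=\Bigl(\frac38+O(\theta)\Bigr)\rho .
$$
As $\mu_i=2+O(\theta)$, we get $S_i=(\frac14+O(\theta))\rho^2$. Altogether $\sum_iS_i=(\frac12+O(\theta))\rho^2$.
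\end{proof}

Let $D'$ be obtained from $D$ by removing one digit of each level, and put
$$
I=\bigl(\Lambda(\emptyset),\Lambda(D')\bigr).
$$
By Lemma~\ref{L-inc} and continuity, $\Lambda$ is strictly increasing under inclusion, so $I\ne\emptyset$. For small $\delta$ we have $I\subset(N-1,N+2)$.

\begin{lem}\label{L-fill}
Every $v\in I$ equals $\Lambda(E)$ for continuum many sets $E$.
\end{lem}

\begin{proof}
Let $E_0\subset D\setminus D'$ be any set of digits of sufficiently high levels. Then $\Lambda(E_0)\le v\le\Lambda(E_0\cup D')$. List $D'$ as $c_1,c_2,\dots$ in the order of nondecreasing level, and put $D_k=\{c_l:l>k\}$. We construct sets $E_k$ with
\begin{equation}\label{greedy}
\Lambda(E_k)\le v\le\Lambda(E_k\cup D_k).
\end{equation}
If $\Lambda(E_{k-1}\cup\{c_k\})\le v$, put $E_k=E_{k-1}\cup\{c_k\}$; then (\ref{greedy}) is inherited. Otherwise put $E_k=E_{k-1}$, and let $s$ be the level of $c_k$. The set $D_k$ contains $A-1\ge4\theta^{-6}$ digits of level $s+1$. So Lemma~\ref{L-inc} gives
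$$
v<\Lambda(E_k)+\theta^{6s}\le\Lambda(E_k\cup D_k),
$$
and (\ref{greedy}) holds again. By continuity, $E=\bigcup_kE_k$ satisfies $\Lambda(E)=v$. Since $E\setminus D'=E_0$, different sets $E_0$ give different sets $E$.
\end{proof}

Now fix $\zeta\in C_0^\infty(-\tau,\tau)$ equal to $1$ on $[-\tau/2,\tau/2]$. In the tables of Lemma~\ref{L-base} replace the arcs (\ref{par}) by the graphs of
$$
\tfrac14t^2+\zeta(t)\bigl(f_i(t)-\tfrac14t^2\bigr).
$$
On each side of $[0,\delta]$ the function $f_i(t)-t^2/4$ is affine with coefficients $O(\delta)$. Thus for small $\delta$ the second derivative of the new function is at least $\frac14$ off $K_i$, and the perimeters change by less than $1$.

We obtain a continuous family of tables with the regularity stated in Theorem~\ref{T1}, where $K$ is the union of the graphs of $f_i|_{K_i}$. All of them satisfy $\LS_N\supset I$. Iterating the orbits, we see that their length spectra contain the open set
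$$
U=\bigcup_{k\ge1}kI,
$$
which contains a half-line. This proves Theorem~\ref{T1}(i). \qed

\section{The inaudible arc (Theorem~\ref{T1}(ii))}

The perimeters of the tables just constructed cover $[9,4N-1]\supset I$. So one of them, $\Omega$, has the following properties.
\begin{itemize}
\item[(P1)] Every number in $U$ is the length of continuum many orbits with all vertices in $K$.
\item[(P2)] $|\partial\Omega|\in I$.
\item[(P3)] Every trajectory with infinitely many reflections has infinite length.
\end{itemize}
Only (P3) needs a proof. If it fails, the reflection points converge to a point $P^*$, and by (B2) they are eventually monotone along the boundary. For $P^*\in K$ this contradicts Lemmas~\ref{L-graze} and~\ref{L-arcs}(iv). For $P^*\notin K$ we rescale so that the curvature at $P^*$ is $1$, and apply Lemma~\ref{L-graze} with $w=f'$.

These properties, and assertion (i), persist under small smooth perturbations of the boundary away from the $N$ singular arcs. We use this freedom to find a boundary point that lies on no periodic orbit.

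\subsection{Proof of Theorem~\ref{T1}(ii): a point missed by all periodic orbits}

Let $\Omega$ be a table which is $C^\infty$ off a compact set $K$ of upper box dimension $\beta<1/2$. Denote by $\EE$ the set of oriented lines $\ell$ such that some $T^k\ell$, $k\ge0$, leaves $\Omega$ at a point of $K$ or leaves it orthogonally. Given $P\in\R^2$, call $\ell\notin\EE$ a \emph{loop line at $P$} if, for some $k\ge1$, the lines $\ell$ and $T^k\ell$ cross transversally at $P$.

A \emph{mirror} is a pair $(P,m)$, where $m$ is a line through $P$. The mirrors form a three-dimensional manifold. Call $(P,m)$ \emph{exceptional} if there are oriented lines $\ell,\ell'$ through $P$, transversal to $m$ and symmetric to each other about the normal to $m$ at $P$, each of which belongs to $\EE$ or is a loop line at $P$.

\begin{lem}\label{L-mirror}
The non-exceptional mirrors are dense.
\end{lem}

\begin{proof}
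Taking the least $k$ in the definition of $\EE$, we see that $\EE$ is covered by countably many Lipschitz images of subsets of $K\times[0,1]$ and of $[0,1]$. Each of these has upper box dimension at most $1+\beta$. Hence $\EE$ is a null set, and $\EE\times\EE$ and $\EE\times\R$ have Hausdorff dimension less than $3$.

Suppose that $\ell,\ell'\in\EE$. If $\ell\ne\ell'$, these lines are transversal and the mirror is a smooth function of the pair. If $\ell=\ell'$, the mirror is a smooth function of $\ell$ and of a point on it. So the mirrors arising in this way form a null set. For almost every $P$ they give a null set of lines $m$.

Next, consider the open set of lines $\ell$ whose first $k$ reflections avoid $K$ and for which $T^k\ell$ is transversal to $\ell$. The crossing point is a smooth map from this surface to $\R^2$. By Sard's theorem, almost every $P$ has only countably many loop lines. By Fubini's theorem, for almost every $P$ the lines of $\EE$ through $P$ have a null set of directions. For such $P$, the lines $m$ arising from pairs that include a loop line form a countable union of null sets.

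Thus for almost every $P$ almost every mirror $(P,m)$ is non-exceptional.
\end{proof}

\begin{lem}\label{L-point}
The table $\Omega$ with the properties (P1)--(P3) can be chosen so that some point $P\in\partial\Omega\setminus K$ is not a vertex of any periodic orbit.
\end{lem}

\begin{proof}
Represent a closed arc of $\partial\Omega$, disjoint from the singular arcs, as the graph of a function $f$ on $[-c,c]$ with $f''>0$. Let $\varphi\in C^\infty(\R)$ be supported in $[-c,c]$, with $(f+\varphi)''>0$ there. Replacing $f$ by $f+\varphi$ gives a table $\Omega_\varphi$. Let $\XX$ be the set of pairs $(\varphi,t)$ with $|\partial\Omega_\varphi|\in I$ and $|t|<c$. It is a nonempty open subset of a Fr\'echet space. To a pair we attach the point $P=(t,f(t)+\varphi(t))$.

Let $\XX_k$ consist of the pairs for which $\Omega_\varphi$ has an orbit through $P$ such that the period is at most $k$, all links have length at least $1/k$, and every vertex either equals $P$ or is at distance at least $1/k$ from $P$. This set is closed in $\XX$. By Baire's theorem it suffices to show that it has no interior.

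Fix $(\varphi,t)\in\XX$. Choose a mirror $(P',m)$ which is non-exceptional for $\Omega_\varphi$ and is very close to the tangent mirror at $P$. By a $C^\infty$-small change of $\varphi$, confined to an arc of diameter less than $1/(2k)$, we obtain a table $\Omega'$ whose boundary passes through $P'$ with tangent $m$. Suppose that the new pair belongs to $\XX_k$, and take the corresponding orbit. Near all its vertices other than $P'$, the tables $\Omega'$ and $\Omega_\varphi$ coincide.

Let $\ell,\ell'$ be the oriented lines from $P'$ to its two neighbours. Follow the orbit along $\ell$ until it first returns to $P'$. Its links lie on the lines $\ell,T\ell,\dots,T^l\ell$, where $l\ge1$ and $T$ is the billiard map of $\Omega_\varphi$. We have $T^l\ell\ne\ell$, because $\ell$ enters $\Omega'$ at $P'$ and $T^l\ell$ leaves it there. If $T^l\ell=\bar\ell$, then $T^{l-j}\ell=\overline{T^j\ell}$ for all $j$. In this case $l$ is odd and the middle reflection is orthogonal, so $\ell\in\EE$. In the remaining case $\ell$ and $T^l\ell$ cross transversally at $P'$.

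Hence $\ell$ belongs to $\EE$ or is a loop line at $P'$. The same holds for $\ell'$. So $(P',m)$ is exceptional, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}(ii): the conclusion}

Fix $\Omega$ and $P$ as in Lemma~\ref{L-point}.

\begin{lem}\label{L-long}
Let $\Gamma\ni P$ be a sufficiently short open arc, and let $\Omega'$ be any table with $\partial\Omega'\supset\partial\Omega\setminus\Gamma$. Then $|\partial\Omega'|\in I$, and every periodic orbit of $\Omega'$ with a vertex outside $\partial\Omega\setminus\Gamma$ has its length in $U$.
\end{lem}

\begin{proof}
By convexity, the new arc lies in the triangle bounded by the chord of $\Gamma$ and the tangents at its endpoints. So $\Omega'\to\Omega$ in the Hausdorff distance as $\Gamma$ shrinks to $P$, and the first claim follows from (P2).

If the second claim fails, there are tables $\Omega_j\to\Omega$ with periodic orbits of lengths $L_j\notin U$ that have vertices converging to $P$. The $L_j$ are bounded, since $U$ contains a half-line. After passing to a subsequence, one of two cases occurs.

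{\sc Case I} (some link converges to a nondegenerate chord). If the periods were unbounded, then by (B1) the whole trajectory of this chord in $\Omega$ would have length at most $\sup L_j$, contrary to (P3). So the periods are bounded. By (B1), a subsequence of the orbits converges to a periodic orbit of $\Omega$ through $P$. This contradicts the choice of $P$.

{\sc Case II} (the longest link tends to zero). By (B2), $L_j=(1+o(1))\,k_j|\partial\Omega_j|$, where $k_j\ge1$ is the number of turns. Along a subsequence, $L_j\to k|\partial\Omega|$ for an integer $k\ge1$. By (P2) this limit lies in the open set $U$, again a contradiction.
\end{proof}

Take such an arc $\Gamma$ disjoint from $K$. The orbits with all vertices in $\partial\Omega\setminus\Gamma$ are the same for $\Omega$ and $\Omega'$. By (P1) they already realize every length in $U$ with the cardinality of the continuum, which is the largest possible. By Lemma~\ref{L-long}, applied to $\Omega'$ and to $\Omega$ itself, the lengths of all other orbits and the multiples of both perimeters lie in $U$. Therefore $\LS(\Omega')=\LS(\Omega)$, with the same multiplicities. Theorem~\ref{T1} is proved. \qed

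\section{Proof of the Sard property (Theorem~\ref{T2})}

Let $\Omega$ be of class $W^2_{2m}$ and $N\le4m+2$. Let $\gamma:\mathbb T\to\partial\Omega$ be the arclength parametrization. For $x\in\mathbb T^N$ put $L(x)=\Pi\bigl((\gamma(x_i))_i\bigr)$. The set $Z$ of $N$-periodic orbits is the critical set of $L$ in the open set where $x_i\ne x_{i+1}$ for all $i$. In this section the constants may depend on $\Omega$, $m$ and the orbit near which we work.

\begin{lem}\label{L-luzin}
The set $Z$ has locally finite $\HH^2$-measure. If $B\subset\mathbb T$ is a null set, then
$$
\HH^2\{x\in Z:\ x_i\in B\mbox{ for some }i\}=0 .
$$
\end{lem}

\begin{proof}
Let $g=1+M|\gamma''|$, where $M$ is the uncentred Hardy--Littlewood maximal operator. Then $g\in L_{2m}$, and $|\gamma'(t)-\gamma'(t')|\le g(t)|t-t'|$ for all $t,t'$.

Fix $\bar x\in Z$ and a small square $Q_0$ centred at $(\bar x_0,\bar x_1)$. For $z=(x_0,x_1)\in Q_0$ let $x_i(z)$, $-2m\le i\le2m+1$, be the consecutive reflection points of the trajectory with this initial link. They depend continuously on $z$. The reflection law reads $c(x_i,x_{i+1})+c(x_i,x_{i-1})=0$, where
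$$
c(t,t')=\Bigl\langle\gamma'(t),\frac{\gamma(t')-\gamma(t)}{|\gamma(t')-\gamma(t)|}\Bigr\rangle,\qquad
\frac{\partial c}{\partial t'}=-\frac{\sin\phi\,\sin\phi'}{|\gamma(t')-\gamma(t)|}.
$$
Off the diagonal this derivative is continuous and nonzero, and locally $|c(t,t')-c(\tilde t,t')|\le Cg(t)|t-\tilde t|$. So the differences $\Delta_i=|x_i(z)-x_i(\tilde z)|$, where $z,\tilde z\in Q_0$, satisfy
$$
\Delta_{i\pm1}\le C\bigl(g(x_i(z))\,\Delta_i+\Delta_{i\mp1}\bigr).
$$
Iterating in both directions, we get $\Delta_i\le G(z)|z-\tilde z|$ for $-2m\le i\le2m+1$, where
$$
G(z)=C\prod_{i=1}^{2m}g(x_i(z))+C\prod_{i=1-2m}^{0}g(x_i(z)).
$$
The maps $z\mapsto(x_i(z),x_{i+1}(z))$ are injective and preserve the measure (\ref{meas}), whose density is continuous and positive. Hence $g(x_i)g(x_{i+1})\in L_{2m}(Q_0)$. Each product in $G$ consists of $m$ such pairs, so $G\in L_2(Q_0)$ by H\"older's inequality.

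Let $F(z)\in\mathbb T^N$ consist of $N$ consecutive points among the $4m+2$ points $x_i(z)$, with the indices read modulo $N$. Every $x\in Z$ near $\bar x$ equals $F(x_0,x_1)$. For every square $Q\subset Q_0$,
$$
\bigl[\diam F(Q)\bigr]^2\le C(\diam Q)^2\inf_QG^2\le C\int_QG^2 .
$$
Summing over fine grids gives $\HH^2(F(Q_0))<\infty$. Covering a null set by nonoverlapping squares of small total area shows that $F$ maps null sets to $\HH^2$-null sets. This proves the second claim for $i=0$. The other indices follow by a cyclic shift.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}(i)}

It suffices to work in a small neighbourhood of an orbit, so we assume that $\HH^2(Z)<\infty$. Let $x,\tilde x\in Z$. At $x$ the vectors $\nabla_{X_i}\Pi$ are outer normals, so by convexity $\langle\nabla_{X_i}\Pi,\gamma(\tilde x_i)-\gamma(x_i)\rangle\le0$. Taylor's formula for $\Pi$ gives $L(\tilde x)\le L(x)+C|\tilde x-x|^2$. By symmetry,
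\begin{equation}\label{quad}
|L(\tilde x)-L(x)|\le C|\tilde x-x|^2 .
\end{equation}
Let $Z'$ be the set of $x\in Z$ such that $\gamma'$ is differentiable at every $x_i$. By Lemma~\ref{L-luzin} and (\ref{quad}), the set $L(Z\setminus Z')$ has measure zero.

At a point $x\in Z'$ the gradient $\nabla L$ is differentiable and vanishes. Therefore
$$
L(x+v)-L(x)=\int_0^1\langle\nabla L(x+tv),v\rangle\,dt=\tfrac12\langle\nabla L(x+v),v\rangle+o(|v|^2).
$$
If $x+v\in Z$, the right-hand side is $o(|v|^2)$. Fix $\e>0$. Let $Z_k$ be the set of $x\in Z'$ such that $|L(\tilde x)-L(x)|\le\e|\tilde x-x|^2$ for all $\tilde x\in Z$ with $|\tilde x-x|\le1/k$. The outer measure of $L(Z_k)$ is at most $C\e\HH^2(Z)$. The sets $Z_k$ increase to $Z'$, so the same bound holds for $L(Z')$. It remains to let $\e\to0$. \qed

\subsection{Proof of Theorem~\ref{T2}(ii)}

By (i), $\LS(\Omega)$ is a null set. Given an arc $\Gamma$, represent a subarc as the graph of a strictly convex function $f$, and divide its domain into three consecutive intervals. With respect to the measure $f''dt$, the barycentre of the middle interval lies strictly between the other two barycentres. So there is a step function $\eta$, with the signs $+,-,+$ on these intervals, such that
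$$
\int\eta f''\,dt=\int t\,\eta f''\,dt=0 .
$$
Then $\eta f''=\varphi''$ for a function $\varphi\ge0$, $\varphi\not\equiv0$, which vanishes together with $\varphi'$ at both ends. For small $\e>0$ the graphs of $f+\e\varphi$ define a strictly decreasing family of tables. Their perimeters fill an interval, which cannot lie in $\LS(\Omega)$. Hence $\Gamma$ is not inaudible. \qed

\section{Appendix}

Here we prove Lemma~\ref{L-graze}. Suppose that such a sequence exists. Replacing $f(t)$ by $f(-t)$ if necessary, and dropping finitely many terms, we may assume that $a_n=t_n-t_{n-1}>0$ and $\sum_{n\ge1}a_n\le1$. Take $w$ as in (\ref{approx}), where $W$ is large and $a_1>W^{-10}$. Put $u=f'$ and $\e=W^{-42}$. All the constants below are absolute.

Fix $n$ and write $a=a_n$, $b=a_{n+1}$. The slopes of the two links at $t_n$ are $u(t_n)-\alpha$ and $u(t_n)+\beta$, where
$$
\alpha=\frac1a\int_{t_{n-1}}^{t_n}\bigl(u(t_n)-u\bigr),\qquad \beta=\frac1b\int_{t_n}^{t_{n+1}}\bigl(u-u(t_n)\bigr).
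$$
By the hypotheses, $a/4\le\alpha\le Wa/2+2\e$ and $b/4\le\beta\le Wb/2+2\e$. From now on $u$, $w$ and the derivatives of $w$ are evaluated at $t_n$. The reflection law is
$$
\frac{\alpha}{1+u(u-\alpha)}=\frac\beta{1+u(u+\beta)} .
$$
Both denominators lie in $[\frac34,\frac54]$. Hence
\begin{equation}\label{refl}
\frac\alpha2\le\beta\le2\alpha,\qquad \beta-\alpha=\frac{2u\,\alpha\beta}{1+u^2}.
\end{equation}
The first relation implies
\begin{equation}\label{rough}
\frac a{8W}\le b\le8Wa\qquad\mbox{whenever }a\ge W^{-14}.
\end{equation}

Now let $W^{-14}\le a\le W^{-10}$, so that $\e\le a^3$. Taylor's formula and (\ref{rough}) give
$$
\alpha=\tfrac12w'a-\tfrac16w''a^2+O(Wa^3),\qquad \beta=\tfrac12w'b+\tfrac16w''b^2+O(W^4a^3).
$$
By (\ref{refl}), $\beta-\alpha=O(W^2a^2)$. Since $w'\ge\frac12$, we deduce that
$$
b=a+O(W^3a^2),\qquad b^2=a^2+O(W^3a^3),\qquad \alpha\beta=\tfrac14(w')^2a^2+O(W^3a^3).
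$$
Substituting this in (\ref{refl}), we obtain
$$
\tfrac12w'(b-a)+\tfrac13w''a^2=\frac{w(w')^2}{2(1+w^2)}\,a^2+O(W^4a^3).
$$
In other words,
$$
\frac ba=1-a\Psi'(t_n)+O(W^4a^2),\qquad\mbox{where }\ \Psi=\tfrac23\log w'-\tfrac12\log(1+w^2).
$$
(The form $e^\Psi dt$ is Lazutkin's length element for the curve with slope $w$.) We have $\Psi'=O(W)$ and $\Psi''=O(W^2)$, and the oscillation of $\Psi$ on $J$ is at most $\log W$. Thus the numbers $Y_n=\log a_n+\Psi(t_n)$ satisfy $Y_{n+1}-Y_n=O(W^4a_n^2)$. Consequently,
\begin{equation}\label{adiab}
|Y_{n+1}-Y_n|\le a_n\qquad\mbox{whenever }\ W^{-14}\le a_n\le W^{-10}.
\end{equation}

Let $k$ be the last index with $a_k>W^{-10}$. By (\ref{rough}), $a_{k+1}\ge W^{-12}$. Suppose that $a_{k+1},\dots,a_n\ge W^{-14}$. Then (\ref{adiab}) gives $Y_{n+1}\ge Y_{k+1}-1$, whence
$$
a_{n+1}\ge\frac{a_{k+1}}{3W}\ge W^{-14}.
$$
By induction $a_n\ge W^{-14}$ for all $n>k$. This contradicts $a_n\to0$, and the lemma is proved. \qed

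\end{document}
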